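\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\HH{\mathcal H}
\def\SS{\mathcal S}
\def\CC{\mathcal C}
\def\PP{\mathcal P}
\def\GG{\mathcal G}
\def\NN{\mathcal N}
\def\TT{\mathcal T}
\def\de{\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{Sing}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\title[The singular set in the thin obstacle problem]{Second order regularity of the singular set in the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in any dimension and at any even frequency, each stratum of the singular set of the thin obstacle problem is locally contained in a manifold of class $C^{2,\log}$, with no exceptional set. This is one derivative more than the $C^{1,\log}$ regularity of Colombo, Spolaor and Velichkov. The proof rests on a monotonicity formula for the difference of two solutions, which also shows that the blow-up is a Lipschitz function of the singular point.

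As a further application, we show that the top stratum and the strata of frequency two are of class $C^\infty$ outside a set of lower dimension. In dimension three, the whole singular set is contained in countably many $C^\infty$ curves. The $C^{2,\log}$ regularity also holds for the lower strata in the classical obstacle problem.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$, let $B_1\subset\R^d$ be the unit ball and let $\Pi:=\{x_d=0\}$. A \emph{solution of the thin obstacle problem} is a function $u\in H^1(B_1)$ which minimizes $\int_{B_1}|\nabla u|^2$ among the functions with the same trace on $\de B_1$ that are even in $x_d$ and nonnegative on $B_1\cap\Pi$. Its \emph{coincidence set} is $\Lambda(u):=\{u=0\}\cap\Pi$, and its \emph{free boundary} $\Gamma(u)$ is the boundary of $\Lambda(u)$ in $B_1\cap\Pi$. The \emph{frequency} of a point $x\in\Gamma(u)$ is the limit as $r\to0$ of the monotone quantity $r\int_{B_r(x)}|\nabla u|^2\big/\int_{\de B_r(x)}u^2$.

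This paper concerns the \emph{singular set} $\sing(u):=\bigcup_{m\ge1}\SS^{2m}$, where $\SS^{2m}$ is the set of points of frequency $2m$. At every $x\in\SS^{2m}$ the blow-up
$$p_x(y):=\lim_{\rho\to0}\rho^{-2m}u(x+\rho y)$$
exists and is a nonzero harmonic polynomial. We set
$$L_x:=\{\xi\in\Pi:\ \de_\xi p_x\equiv0\},\qquad \SS^{2m}_k:=\{x\in\SS^{2m}:\ \dim L_x=k\},\qquad 0\le k\le d-2.$$
We say that a set is \emph{locally contained} in a manifold of a given class if each of its points has a neighborhood in which the set lies in one such manifold.

\subsection{State of the art}
The optimal regularity of $u$ was proved by Athanasopoulos and Caffarelli \cite{AC}, and the regularity of $\Gamma(u)$ at the points of frequency $3/2$ by Athanasopoulos, Caffarelli and Salsa \cite{ACS}. Garofalo and Petrosyan \cite{GP} proved the uniqueness of the blow-up at singular points and covered $\SS^{2m}_k$ by countably many $k$-dimensional $C^1$ manifolds. By means of a logarithmic epiperimetric inequality, Colombo, Spolaor and Velichkov \cite[Theorem 5]{CSV} improved the class of these manifolds to $C^{1,\log}$. Savin and Yu \cite{SY} later obtained a better power of the logarithm. To our knowledge, $C^{1,\log}$ is the best regularity known for a whole stratum.

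More is known after removing an exceptional set. Building on the work of Figalli and Serra \cite{FS} on the classical obstacle problem, Fern\'andez-Real and Jhaveri \cite{FJ} proved that, if $m=1$ or $k=d-2$, then $\SS^{2m}_k$ is covered by countably many $C^2$ manifolds outside a set of dimension at most $k-1$. Their argument does not cover the strata with $m\ge2$ and $k<d-2$, where $p_x$ may vanish on a subset of $\Pi$ larger than $L_x$. Franceschini and Serra \cite{FrSe} proved a $C^{1,1}$-type result for the whole free boundary outside a set of dimension $d-3$. For the classical obstacle problem, Franceschini and Zato\'n \cite{FZ} covered the singular set by $C^\infty$ hypersurfaces outside a set of dimension $d-2$.

In all these works the regularity of the manifolds is read off from the rate at which $u$ approaches a polynomial at a single point. This approach has a limit. In the classical obstacle problem there are \emph{anomalous points}, at which the convergence to the blow-up is slower than any power \cite{FS}.

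\subsection{Main results}
We compare the solution with its own translations and rotations, rather than with its blow-up. The slowly decaying part of $u-p_x$ then cancels, and the strata turn out to be more regular than the rate of convergence suggests.

\subsubsection{Dependence of the blow-up on the point}

\begin{theo}[Lipschitz continuity of the blow-ups]\label{t:lip}
Let $u$ be a solution of the thin obstacle problem and let $x_0\in\SS^{2m}_k$. There are $r_0,C>0$ such that, for all $x,x'\in\SS^{2m}\cap B_{r_0}(x_0)$,
\begin{equation}\label{e:lip}
\|p_{x'}-p_x\|_{L^2(B_1)}\le C|x'-x|\qquad\text{and}\qquad\|\de_{x'-x}\,p_x\|_{L^2(B_1)}\le C|x'-x|^2.
\end{equation}
In particular, near $x_0$ the set $\SS^{2m}$ is contained in a $k$-dimensional $C^{1,1}$ manifold.
\end{theo}

\subsubsection{Regularity of all the strata}
The main result of the paper is the following.

\begin{theo}[$C^{2,\log}$ regularity of the singular set]\label{t:main}
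Let $u$ be a solution of the thin obstacle problem. For every $m\ge1$ and $0\le k\le d-2$, the stratum $\SS^{2m}_k$ is locally contained in a $k$-dimensional submanifold of $\Pi$ of class $C^{2,\log}$. Precisely, the manifold is the graph of a $C^2$ map whose second derivatives have modulus of continuity $C|\log r|^{-\eps}$, with $\eps=\frac1{8(d-2)}$.
\end{theo}

Thus we gain one derivative over \cite{CSV,SY}. We also remove from the $C^2$ result of \cite{FJ} both the exceptional set and the restrictions on $m$ and $k$.

\subsubsection{Smoothness of the nondegenerate strata}
Let $\NN^{2m}_k$ be the set of points $x\in\SS^{2m}_k$ such that $\{p_x=0\}\cap\Pi=L_x$. If $m=1$ or $k=d-2$, then $\NN^{2m}_k=\SS^{2m}_k$.

\begin{theo}[$C^\infty$ regularity]\label{t:smooth}
Let $m,k\ge1$. There is a set $\GG\subset\NN^{2m}_k$ such that
\begin{itemize}
\item[(i)] $\GG$ is locally contained in a $k$-dimensional $C^\infty$ manifold;
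\item[(ii)] $\NN^{2m}_k\setminus\GG$ has Hausdorff dimension at most $k-1$, and is countable if $k=1$.
\end{itemize}
In particular, if $d=3$, then $\sing(u)$ is contained in countably many $C^\infty$ curves.
\end{theo}

\begin{oss}
One would like to cover every stratum, with no exceptional set, by countably many $C^\infty$ manifolds of its dimension. We prove this only for $d=3$. For $d\ge4$ the question remains open, and we do not claim that the class $C^{2,\log}$ is optimal.
\end{oss}

\subsubsection{The classical obstacle problem}
Let now $u\ge0$ solve $\Delta u=\chi_{\{u>0\}}$ in $B_1$. Let $\Sigma$ be the set of free boundary points $x$ at which the blow-up $p_x$ is a quadratic polynomial, and let $\Sigma_k:=\{x\in\Sigma:\dim\{p_x=0\}=k\}$. By \cite{FS} and the frequency gap of Franceschini and Savin \cite{FrSa}, the top stratum $\Sigma_{d-1}$ is locally contained in a $C^{1,1}$ hypersurface. The lower strata are known to be $C^{1,\log}$ \cite{CSV18,FS}, and $C^2$ outside a set of lower dimension \cite{FS}.

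\begin{theo}[Lower strata of the classical obstacle problem]\label{t:classical}
Let $k\le d-2$. Then \eqref{e:lip} holds for $x,x'\in\Sigma$ near any point of $\Sigma_k$. Moreover, $\Sigma_k$ is locally contained in a $k$-dimensional $C^{2,\log}$ manifold, with an exponent $\eps=\eps(d)>0$.
\end{theo}

\subsection{Organization of the paper}
Section \ref{s:prelim} collects notation and known results. In Section \ref{s:mono} we prove the monotonicity formula. It is in the spirit of the formulas of Monneau \cite{Mo} and Garofalo--Petrosyan \cite{GP} for $u-p_x$, but neither of the two solutions being compared has to be homogeneous. It relies instead on the small capacity of the coincidence set, a fact used in \cite{FS,FJ} to classify second blow-ups. Sections \ref{s:lip}, \ref{s:main}, \ref{s:smooth} and \ref{s:classical} contain the proofs of Theorems \ref{t:lip}, \ref{t:main}, \ref{t:smooth} and \ref{t:classical}.

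\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We fix $m$ and write $\kappa:=2m$ and $u^x:=u(x+\cdot)$. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\de B_1)$, and by $\PP_\ell$ the space of $\ell$-homogeneous harmonic polynomials. We use the rescaled norms
$$\|w\|_{\ell,\rho}:=\|\rho^{-\ell}w(\rho\,\cdot)\|_{L^2(B_1)},\qquad\|w\|^*_{\ell,\rho}:=\|\rho^{-\ell}w(\rho\,\cdot)\|_{H^1(B_{1/2})}.$$

For $\ell$-homogeneous polynomials $P,Q$ we set $(P,Q):=P(\de)Q$. This is a scalar product. We fix a radial function $\varphi\in C^\infty_c(B_{1/2}\setminus\overline B_{1/4})$ with $\int\varphi=1$, we let $\varphi_\rho:=\rho^{-d}\varphi(\cdot/\rho)$, and we define
$$J_\rho(P,w):=P(\de)(w*\varphi_\rho)(0).$$
Then $|J_\rho(P,w)|\le C\|P\|\,\|w\|_{\ell,\rho}$ and $J_\rho(P,Q)=(P,Q)$. In particular $J_\rho(P,w)\to(P,Q)$ whenever $\|w-Q\|_{\ell,\rho}\to0$. Setting $P^\xi(y):=(\xi\cdot y)P(y)$, we have $J_\rho(P^\xi,w)=J_\rho(P,\de_\xi w)$. We shall also use Hobson's formula
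\begin{equation}\label{e:hobson}
P(\de)\,f(|y|)=P(y)\,\big[(r^{-1}\de_r)^\ell f\big](|y|)\qquad\text{for }P\in\PP_\ell.
\end{equation}

\subsection{Known results}
A solution $u$ is superharmonic, and is harmonic outside $\Lambda(u)$. It is $C^{1,1/2}$ up to $\Pi$ from both sides \cite{AC}. We need the following facts on singular points.

\begin{teo}[{\cite{GP}, \cite[Theorem 4 and Proposition 7.1]{CSV}}]\label{t:known}
For $x\in\SS^\kappa$, the blow-up $p_x\in\PP_\kappa\setminus\{0\}$ is even in $x_d$ and nonnegative on $\Pi$, and it depends continuously on $x$. The value $\kappa$ is isolated among the possible frequencies. For $x$ in a compact subset of $\SS^\kappa$ and $\rho$ small,
\begin{equation}\label{e:known}
\|\rho^{-\kappa}u^x(\rho\,\cdot)-p_x\|_{L^1(\de B_1)}\le C|\log\rho|^{-\frac1{d-2}}.
\end{equation}
\end{teo}

Since the frequency is upper semicontinuous, $\SS^\kappa$ is locally compact. We set $\omega(\rho):=|\log\rho|^{-\eps}$, with $\eps$ as in Theorem \ref{t:main}. The right-hand side of \eqref{e:known} is then $C\omega(\rho)^8$.

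We use Whitney's extension theorem in the following form (\cite{Wh}, \cite[Chapter VI]{St}). Let $\varpi$ be a concave modulus of continuity. Let $T_x$ be a bounded family of polynomials of degree at most $j$, indexed by the points of a bounded set, such that
$$|D^i(T_x-T_{x'})(x')|\le C|x-x'|^{j-i}\varpi(|x-x'|)\qquad\text{for }0\le i\le j.$$
Then the $T_x$ are the Taylor polynomials of a function of class $C^{j,\varpi}$. If the $T_x$ are truncations of formal series and the condition holds for every $j$, the function can be taken $C^\infty$.

\subsection{Differences and derivatives of solutions}
We denote by $\CC(R)$ the set of functions $w\in C(B_R)$ whose positive and negative parts $w_\pm$ are subharmonic. By a \emph{Killing field} we mean $X=(\xi+\Omega y)\cdot\nabla$, where $\xi\in\Pi$ and $\Omega$ is an antisymmetric matrix with $\Omega e_d=0$.

\begin{lemma}\label{l:class}
{\rm(i)} If $u_1,u_2$ are solutions in $B_R$ and $X$ is a Killing field, then $u_1-u_2$ and $Xu_1$ belong to $\CC(R)$.

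{\rm(ii)} If $w\in\CC(1)$, $q$ is harmonic in $B_1$ and $s<1$, then $\Delta(w^2)\ge2|\nabla w|^2$ and
\begin{gather}
\|w\|_{L^\infty(B_s)}+\|\nabla w\|_{L^2(B_s)}+|\Delta w|(B_s)\le C_s\|w\|_{L^1(B_1)},\label{e:cacc}\\
\|\nabla(w-q)\|^2_{L^2(B_s)}\le C_s\|w-q\|_{L^2(B_1)}\big(\|w\|_{L^2(B_1)}+\|q\|_{L^2(B_1)}\big).\label{e:interp}
\end{gather}
\end{lemma}

\begin{proof}
A continuous nonnegative function which is subharmonic where it is positive is subharmonic. The set $\{u_1>u_2\}$ does not meet $\Lambda(u_1)$, so there $\Delta(u_1-u_2)=-\Delta u_2\ge0$. The function $Xu_1$ is continuous, is harmonic outside $\Lambda(u_1)$, and vanishes on $\Lambda(u_1)$. This gives (i).

The inequality for $w^2$ and \eqref{e:cacc} are standard for the nonnegative subharmonic functions $w_\pm$, and hence hold for $w$. For $f:=w-q$ we deduce $\Delta(f^2)\ge2|\nabla f|^2-2q\Delta f$. Testing with a cutoff $\chi\ge0$ gives $2\int\chi|\nabla f|^2\le\int f^2\Delta\chi+2\int f\Delta(\chi q)$, which implies \eqref{e:interp}.
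\end{proof}

Since $p_x$ is itself a solution, \eqref{e:known} and \eqref{e:cacc} give
\begin{equation}\label{e:rate}
\|\rho^{-\kappa}u^x(\rho\,\cdot)-p_x\|_{L^\infty(B_1)}+\|\rho^{-\kappa}u^x(\rho\,\cdot)-p_x\|_{H^1(B_1)}\le C\omega(\rho)^8.
\end{equation}
By \eqref{e:interp}, for bounded $\xi\in\Pi$ and $X=\Omega y\cdot\nabla$ with $\Omega$ bounded, we also have
\begin{equation}\label{e:rate2}
\|\de_\xi u^x-\de_\xi p_x\|^*_{\kappa-1,\rho}+\|Xu^x-Xp_x\|^*_{\kappa,\rho}\le C\omega(\rho)^4.
\end{equation}

Given $\eta\in C^\infty(\de B_1)$, we denote by $\CC_\eta(R)$ the set of $w\in\CC(R)$ which are harmonic near every $y\in B_R\setminus\{0\}$ with $y/|y|\in\supp(1-\eta)$.

\begin{lemma}[The coincidence set has small capacity]\label{l:cone}
Let $x_0\in\SS^\kappa$ and $\delta>0$. There are $R>0$ and $\eta\in C^\infty(\de B_1)$, with $\|\eta\|_{H^1(\de B_1)}\le\delta$, such that the following holds. If $x\in\SS^\kappa\cap B_R(x_0)$ and $O$ is a rotation fixing $e_d$ with $|O-I|\le R$, then $u^x(Oy)>0$ for all $y\in\Pi\cap B_R\setminus\{0\}$ with $y/|y|\in\supp(1-\eta)$.
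\end{lemma}

\begin{proof}
The even harmonic polynomial $p_{x_0}$ does not vanish identically on $\Pi$. Hence the algebraic set $Z:=\{p_{x_0}=0\}\cap\Pi\cap\de B_1$ has finite $\HH^{d-3}$ measure, and so it has zero capacity in $\de B_1$. We can therefore choose $\eta$ equal to $1$ near $Z$ and with $H^1$ norm at most $\delta$. Then $p_{x_0}\ge c>0$ on $\Pi\cap\supp(1-\eta)$, and the claim follows from \eqref{e:rate} and the continuity of $x\mapsto p_x$.
\end{proof}

In particular, for $x,x'$ and $O$ as in the lemma, the functions $u^{x'}-u^x\circ O$ and $Xu^x$ belong to $\CC_\eta(R)$.

\section{A monotonicity formula and its consequences}\label{s:mono}

In this section we fix an integer $\ell\ge1$, and the constants depend only on $d$ and $\ell$. We set $\alpha:=2\ell+d-2$ and $\lambda(j):=j(j+d-2)$. To a function $w$ we associate
$$W(t,\theta):=e^{\ell t}w(e^{-t}\theta),\qquad\theta\in\de B_1.$$
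We denote by $W_=$ and $W_<$ the projections of $W(t,\cdot)$ on the spherical harmonics of degree equal to $\ell$ and less than $\ell$. We define
$$b_w:=W_=-\alpha^{-1}\de_tW_=,\qquad D_w:=\|\de_tW\|^2+\|W-W_=\|^2_{H^1(\de B_1)},\qquad E_w:=\|b_w\|^2+D_w.$$
Adding $P\in\PP_\ell$ to $w$ adds $P$ to $b_w$ and does not change $D_w$. Moreover, $E_w$ is comparable to $\|\de_tW\|^2+\|W\|_{H^1(\de B_1)}^2$. Hence
\begin{equation}\label{e:E}
\int_{I_\rho}E_w\,dt\le C\big(\|w\|^*_{\ell,\rho}\big)^2,\qquad\text{where }I_\rho:=\{t:\ \rho/4<e^{-t}<\rho/2\}.
\end{equation}

\begin{prop}[Monotonicity formula]\label{p:mono}
There are $\delta_\ell,c,C>0$ with the following property. If $\|\eta\|_{H^1(\de B_1)}\le\delta_\ell$ and $w\in\CC_\eta(R)$, then there is a function $\Psi$ on $(-\log R,\infty)$ such that
\begin{equation}\label{e:mono}
\big|\Psi-\|b_w\|^2\big|\le CD_w\quad\text{a.e.}\qquad\text{and}\qquad\Psi'\le-cD_w\quad\text{in distributions.}
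\end{equation}
\end{prop}

\begin{proof}
We write $D=D_w$, $\delta=\delta_\ell$ and $\mathfrak a(f,g):=\int_{\de B_1}(\nabla_\theta f\cdot\nabla_\theta g-\lambda(\ell)fg)$.

\emph{Step 1. The energy inequality.} Let $H(t):=\|W(t)\|^2$. We write $\Delta(w^2)\ge2|\nabla w|^2$ in the variables $(t,\theta)$ and integrate in $\theta$. This gives
$$H''-\alpha H'\ge2\|\de_tW\|^2+2\mathfrak a(W,W).$$
Since $\mathfrak a(W,W)\ge c\|W-W_=\|^2_{H^1}-C\|W_<\|^2$, there are $c_0,C_0>0$ such that
\begin{equation}\label{e:step1}
(H-\alpha^{-1}H')'\le-c_0D+C_0\|W_<\|^2.
\end{equation}
Moreover,
$$H-\alpha^{-1}H'=\|W-\alpha^{-1}\de_tW\|^2-\alpha^{-2}\|\de_tW\|^2=\|b_w\|^2+O(D).$$

\emph{Step 2. The low modes.} Let $\phi$ be a normalized spherical harmonic of degree $j<\ell$, and set
$$Y_\phi=(Y_1,Y_2):=\big(\langle W,\phi\rangle,\ \langle\de_tW,(1-\eta)\phi\rangle\big).$$
Then $|Y_\phi|^2\le CD$ and $Y_1'=Y_2+\langle\de_tW,\eta\phi\rangle$. Near $\supp(1-\eta)$ we have $\de_t^2W-\alpha\de_tW+\Delta_\theta W+\lambda(\ell)W=0$. Since $\mathfrak a(W_=,\cdot)=0$, it follows that
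$$Y_2'-\alpha Y_2=\mathfrak a\big(W,(1-\eta)\phi\big)=-\big(\lambda(\ell)-\lambda(j)\big)Y_1-\mathfrak a(W-W_=,\eta\phi).$$
As $\|\eta\phi\|_{H^1}\le C\delta$, we obtain
$$Y_\phi'=BY_\phi+O(\delta\sqrt D),\qquad B:=\begin{pmatrix}0&1\\ \lambda(j)-\lambda(\ell)&\alpha\end{pmatrix}.$$
The eigenvalues of $B$ are $\ell-j$ and $\ell+j+d-2$, and both are positive. Hence the quadratic form $\mathcal Q_j(Y):=\int_0^\infty|e^{-sB}Y|^2ds$ is well defined and satisfies $\nabla\mathcal Q_j(Y)\cdot BY=|Y|^2$. Therefore
\begin{equation}\label{e:step2}
\frac d{dt}\mathcal Q_j(Y_\phi)\ge|Y_\phi|^2-C\delta D\ge\langle W,\phi\rangle^2-C\delta D.
\end{equation}

\emph{Step 3. Conclusion.} Let $\Psi:=H-\alpha^{-1}H'-C_0\sum_\phi\mathcal Q_j(Y_\phi)$, where $\phi$ runs over an orthonormal basis of spherical harmonics of degrees $j<\ell$. The first claim in \eqref{e:mono} is then clear. By \eqref{e:step1} and \eqref{e:step2} we have $\Psi'\le-(c_0-C\delta)D$, and it suffices to take $\delta$ small.
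\end{proof}

For the rest of the section we assume $\|\eta\|_{H^1}\le\delta_\ell$. The first consequence is a three-ball inequality, which has no loss at the resonant degree $\ell$.

\begin{cor}\label{c:three}
If $w\in\CC_\eta(R)$ and $0<\sigma\le\rho\le R$, then
\begin{equation}\label{e:three}
\|w\|_{\ell,\rho}\le C\|w\|_{\ell,R}+C(\sigma/\rho)^c\|w\|_{\ell,\sigma}.
\end{equation}
In particular, if $\|w\|_{\ell,\sigma}$ stays bounded as $\sigma\to0$, then
\begin{equation}\label{e:contr}
\|w\|_{\ell,\rho}\le C\|w\|_{\ell,R}\qquad\text{for all }\rho\le R.
\end{equation}
\end{cor}

\begin{proof}
We may assume $\rho<R/8$. By \eqref{e:cacc}, \eqref{e:E} and \eqref{e:mono}, there are Lebesgue points $t_0\in I_R$ and $t_1\in I_\sigma$ of $\Psi$ with $\Psi(t_0)\le C\|w\|^2_{\ell,R}$ and $\Psi(t_1)\ge-C\|w\|^2_{\ell,\sigma}$. Since $\Psi\ge-CD_w$, we have $\Psi'\le2c\Psi$ for some $c>0$. Thus both $\Psi$ and $e^{-2ct}\Psi$ are nonincreasing. As $I_{4\rho}\subset(t_0,t_1)$, we get
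$$-C(\sigma/\rho)^{2c}\|w\|^2_{\ell,\sigma}\le\Psi\le C\|w\|^2_{\ell,R}\qquad\text{on }I_{4\rho}.$$
By \eqref{e:mono}, the integral of $D_w$ on $I_{4\rho}$ is controlled by the oscillation of $\Psi$ there, and $\|b_w\|^2\le\Psi+CD_w$. Hence $\int_{I_{4\rho}}E_w$ is bounded by a constant times the square of the right-hand side of \eqref{e:three}. Finally, $\|w\|^2_{\ell,\rho}\le C\int_{I_{4\rho}}\|W\|^2$, because $w^2$ is subharmonic.
\end{proof}

The second consequence comes from polarizing \eqref{e:mono}. If one can add large multiples of approximately $\pm P$ to $w$ without leaving $\CC_\eta$, then the component of $w$ along $P$ is almost conserved.

\begin{lemma}[Almost conservation]\label{l:cons}
Let $P\in\PP_\ell$, $0<\sigma\le\rho/2$, $N\ge1$ and $M>0$. Let $w\in H^1(B_{\rho/2})$ and $w^+,w^-\in\CC_\eta(\rho)$ satisfy
$$\|P\|\le M,\qquad\|w\|^*_{\ell,s}\le M,\qquad\|w^\pm-w\mp NP\|^*_{\ell,s}\le M/N\qquad\text{for }s\in\{\sigma,\rho\}.$$
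Then $|J_\rho(P,w)-J_\sigma(P,w)|\le CM^2/N$.
\end{lemma}

\begin{proof}
Let $f:=w^\pm\mp NP$. For a.e. $t\in I_\rho$ and $t'\in I_\sigma$ we have $t<t'$, so Proposition \ref{p:mono} applied to $w^\pm$ gives
$$\|b_f(t')\pm NP\|^2\le\|b_f(t)\pm NP\|^2+CD_f(t)+CD_f(t').$$
Expanding the squares, we find $\pm\langle b_f(t')-b_f(t),P\rangle\le CN^{-1}(E_f(t)+E_f(t'))$. Replacing $f$ by $w$ on the left produces an error of at most $M\big(E_{f-w}(t)^{1/2}+E_{f-w}(t')^{1/2}\big)$. Using both signs and \eqref{e:E}, we obtain
\begin{equation}\label{e:double}
\int_{I_\rho}\int_{I_\sigma}\big|\langle b_w(t')-b_w(t),P\rangle\big|\,dt'\,dt\le CM^2/N.
\end{equation}

It remains to write $J_\rho$ as an average of $b_w$. Let $g:=(r^{-1}\de_r)^\ell\varphi$ and $\gamma(t):=(-1)^\ell e^{-(2\ell+d)t}g(e^{-t})$. By \eqref{e:hobson}, $J_1(P,w)=\int\gamma\,\langle W,P\rangle\,dt$. We have $\int e^{\alpha t}\gamma\,dt=\pm\int rg(r)\,dr=0$, since $rg$ is the derivative of a function with compact support in $(0,1)$. Hence $\gamma=\mu+\alpha^{-1}\mu'$ for some $\mu\in C_c^\infty(I_1)$. Integrating by parts and rescaling, we get
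$$J_s(P,w)=\int\mu(t+\log s)\,\langle b_w(t),P\rangle\,dt\qquad\text{for every }s.$$
The choice $w=P\neq0$ shows that $\int\mu\ne0$. Thus $J_\sigma(P,w)-J_\rho(P,w)$ is the integral of $\langle b_w(t')-b_w(t),P\rangle$ against the bounded weight $\mu(t+\log\rho)\mu(t'+\log\sigma)/\int\mu$, and the claim follows from \eqref{e:double}.
\end{proof}

\section{Lipschitz continuity of the blow-ups: Proof of Theorem \ref{t:lip}}\label{s:lip}

We translate so that $x_0=0$. We take $\eta$ and $R$ from Lemma \ref{l:cone} with $\delta=\min\{\delta_{\kappa-1},\delta_\kappa\}$, and we reduce $R$ so that $R<1/e$ and \eqref{e:rate} holds for $\rho\le R$. The radius $r_0\ll R$ will be reduced finitely many times. In this section and the next, the constants may depend on $u$, $x_0$ and $R$, but not on $r_0$.

For distinct points $x,x'\in\SS^\kappa\cap\overline B_{r_0}$ we write
\begin{equation}\label{e:notation}
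h:=x'-x,\qquad r:=|h|,\qquad w:=u^{x'}-u^x,\qquad v:=\de_hu^x.
\end{equation}
Both $w$ and $v$ belong to $\CC_\eta(R)$.

\emph{Step 1. The difference.} We have $w=O(|y|^\kappa)$ by \eqref{e:rate}, and $|w|\le Cr$ because $u$ is Lipschitz. By \eqref{e:contr},
\begin{equation}\label{e:w}
\|w\|_{\kappa,\rho}\le Cr\qquad\text{for all }\rho\le R.
\end{equation}
Letting $\rho\to0$ gives the first estimate in \eqref{e:lip}.

\emph{Step 2. The derivative.} We claim that
\begin{equation}\label{e:v}
\|v\|_{\kappa,\rho}\le Cr\quad\text{and}\quad\|v-w\|_{\kappa,\rho}\le Cr^2/\rho\qquad\text{for }r\le\rho\le R/2.
\end{equation}
Since $w=\int_0^1v(\cdot+sh)\,ds$, for $2r\le\rho\le R/2$ we have $\|v-w\|_{L^2(B_\rho)}\le r\|\nabla v\|_{L^2(B_{3\rho/2})}$. By \eqref{e:cacc}, there is $C_1\ge1$ such that
\begin{equation}\label{e:vw}
\|v-w\|_{\kappa,\rho}\le C_1(r/\rho)\|v\|_{\kappa,2\rho}.
\end{equation}
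With \eqref{e:w}, this gives $\|v\|_{\kappa,\rho}\le Cr+\frac12\|v\|_{\kappa,2\rho}$ for $2C_1r\le\rho\le R/2$. We iterate this inequality starting from $\rho\in[R/2,R]$, where $\|v\|_{\kappa,\rho}\le Cr$ is trivial. We obtain $\|v\|_{\kappa,\rho}\le Cr$ for $2C_1r\le\rho\le R$, and so for $r\le\rho\le R$. The second estimate in \eqref{e:v} follows from \eqref{e:vw} if $\rho\ge2r$, and from the triangle inequality otherwise.

By \eqref{e:rate}, $\|v-\de_hp_x\|_{\kappa-1,\rho}\to0$ as $\rho\to0$. We can thus apply \eqref{e:contr} with $\ell=\kappa-1$ in $B_r$, and we get
$$\|\de_hp_x\|_{L^2(B_1)}\le C\|v\|_{\kappa-1,r}=Cr\|v\|_{\kappa,r}\le Cr^2.$$
This completes the proof of \eqref{e:lip}.

\emph{Step 3. The $C^{1,1}$ manifold.} Let $n_1,\dots,n_{d-1-k}$ be a basis of the orthogonal complement of $L_0$ in $\Pi$. By \eqref{e:lip} and Whitney's theorem, there are $F_j\in C^{1,1}(\Pi)$ such that
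$$F_j(x)=0\quad\text{and}\quad\de_\xi F_j(x)=(\de_{n_j}p_0,\de_\xi p_x)\qquad\text{for }x\in\SS^\kappa\cap\overline B_{r_0},\ \xi\in\Pi.$$
The matrix $\de_{n_i}F_j(0)$ is the Gram matrix of the linearly independent polynomials $\de_{n_j}p_0$. The implicit function theorem concludes the proof.\qed

\section{Second order regularity: Proof of Theorem \ref{t:main}}\label{s:main}

If $k=0$, the point $x_0$ is isolated in $\SS^\kappa$ by Theorem \ref{t:lip}. We assume $k\ge1$ and keep the setting of Section \ref{s:lip}.

\subsection{Slopes and approximate curvatures}
Let $L:=L_0$, let $L^\perp$ be its orthogonal complement in $\Pi$, and let $\pi$ be the orthogonal projection on $L$. Let $K:=\SS^\kappa_k\cap\overline B_{r_0}$. For $x\in K$, the form $G_x(\xi,\xi'):=(\de_\xi p_x,\de_{\xi'}p_x)$ on $\Pi$ has kernel $L_x$ and is uniformly positive definite on $L^\perp$. By Theorem \ref{t:lip} it is Lipschitz in $x$.

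Hence for every $a\in L$ there is a unique $\xi_x(a)\in L_x$ with $\pi\xi_x(a)=a$, and the linear map $\xi_x$ is Lipschitz in $x$. For $x,x'\in K$ we have $h-\xi_x(\pi h)\in L^\perp$, so \eqref{e:lip} gives
\begin{equation}\label{e:secant}
|h-\xi_x(\pi h)|\le Cr^2\qquad\text{and}\qquad|\pi h|\ge r/2.
\end{equation}
Thus $K$ is a graph over $\pi(K)$. It suffices to fix a unit vector $n\in L^\perp$ and to extend the function $\pi x\mapsto n\cdot x$ from $\pi(K)$ to a $C^{2,\log}$ function on $L$.

Let $n_x\in L^\perp$ be defined by $G_x(n_x,\xi)=n\cdot\xi$ for all $\xi\in L^\perp$, and let $P_x:=\de_{n_x}p_x\in\PP_{\kappa-1}$. The polynomial $P_x$ is Lipschitz in $x$. We define the \emph{slope} $s_x\in L$ by
\begin{equation}\label{e:slope}
(P_x,\de_\xi p_x)=n\cdot\xi-s_x\cdot\pi\xi\qquad\text{for all }\xi\in\Pi.
\end{equation}
We define the \emph{curvature at scale $\rho$} as the symmetric operator $A^\rho_x$ on $L$ given by
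$$A_x^\rho a\cdot a':=-J_\rho\big(P_x,\de_{\xi_x(a)}\de_{\xi_x(a')}u^x\big)=-J_\rho\big(P_x^{\xi_x(a')},\de_{\xi_x(a)}u^x\big).$$

The key point is that both $P_x$ and $P_x^\zeta$, for $\zeta\in L_x$, are generated by symmetries of the problem. The first comes from a translation. For the second, consider the infinitesimal rotation $X:=(\zeta\cdot y)\de_{n_x}-(n_x\cdot y)\de_\zeta$. Since $\de_\zeta p_x=0$, we have
\begin{equation}\label{e:key}
P_x^\zeta=Xp_x\in\PP_\kappa.
\end{equation}

\begin{lemma}\label{l:four}
Let $x,x'\in K$, $\xi\in\Pi$, $\zeta\in L_x$ with $|\zeta|\le1$, and $2\sigma\le\rho\le R/2$. Then
\begin{align}
|J_\rho(P_x,\de_\xi u^x)-(P_x,\de_\xi p_x)|&\le C\omega(\rho)^2\|\de_\xi u^x\|_{\kappa-1,\rho},\label{e:c1}\\
|J_\rho(P_x^\zeta,\de_\xi u^x)-J_\sigma(P_x^\zeta,\de_\xi u^x)|&\le C\omega(\rho)^2\big(\|\de_\xi u^x\|_{\kappa,\rho}+\|\de_\xi u^x\|_{\kappa,\sigma}\big).\label{e:c2}
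\end{align}
If moreover $\rho\ge r$, then, with the notation \eqref{e:notation},
\begin{align}
|J_\rho(P_x^\zeta,w)-(P_x^\zeta,p_{x'}-p_x)|&\le Cr\,\omega(\rho)^2,\label{e:c3}\\
|J_\rho(P_x,w)|&\le Cr\rho\,\omega(\rho)^4.\label{e:c4}
\end{align}
\end{lemma}

\begin{proof}
For the first three estimates we use Lemma \ref{l:cons} with $N:=\omega(\rho)^{-2}$ and $M\le C$. Notice that $N\omega(s)^4\le1/N$ for $s\le\rho$.

For \eqref{e:c1}, we normalize $\xi$ so that $\|\de_\xi u^x\|_{\kappa-1,\rho}=1$. By \eqref{e:contr} and \eqref{e:cacc}, $\|\de_\xi u^x\|^*_{\kappa-1,s}\le C$ for all $s\le\rho$. By \eqref{e:rate2}, the lemma applies to $\de_\xi u^x$ with $\ell=\kappa-1$ and $w^\pm:=\de_\xi u^x\pm N\de_{n_x}u^x$. We then let $\sigma\to0$.

For \eqref{e:c2}, we normalize $\xi$ so that the sum of the two norms is $1$. We take $\ell=\kappa$ and $w^\pm:=\de_\xi u^x\pm NXu^x$, and we use \eqref{e:key} and \eqref{e:rate2}.

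For \eqref{e:c3}, let $O_\tau$ be the group of rotations generated by $X$. Since $N\le\omega(r)^{-2}$, the number $N^3r$ is small. The functions
$$w^\pm:=\frac{u^{x'}-u^x\circ O_{\mp Nr}}r=\frac wr+\frac1r\int_{\mp Nr}^0(Xu^x)\circ O_\tau\,d\tau$$
belong to $\CC_\eta(R)$ by Lemma \ref{l:cone}. By \eqref{e:key} and \eqref{e:rate2}, for $s\le\rho$,
$$\|w^\pm-w/r\mp NP_x^\zeta\|^*_{\kappa,s}\le CN\big(\omega(\rho)^4+Nr\big)\le C/N.$$
Moreover $\|w/r\|^*_{\kappa,s}\le C$ by \eqref{e:w}. We apply the lemma to $w/r$ with $\ell=\kappa$ and let $\sigma\to0$.

We finally prove \eqref{e:c4}. The radial function $\varphi-\varphi_{1/2}$ has mean zero, so it is the Laplacian of a radial function in $C_c^\infty(B_{1/2})$ which is constant near the origin. By \eqref{e:hobson}, there is a smooth function $\psi$, supported in $(0,1/2)$, such that
\begin{equation}\label{e:dyadic}
J_s(P_x,w)-J_{s/2}(P_x,w)=s^{4-d-2\kappa}\int P_x(y)\,\psi(|y|/s)\,d(\Delta w)(y).
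\end{equation}
Let $s\le\rho$ and $y\in B_s\cap\supp\Delta w$. Then $y\in\Pi$, and one of $u^x(y)$, $u^{x'}(y)$ vanishes. By \eqref{e:rate} and \eqref{e:lip},
$$p_x(y)\le C\big(\omega(s)^8+r\big)s^\kappa\le C\omega(\rho)^8s^\kappa.$$
Since $p_x\ge0$ on $\Pi$, we have $P_x(y)^2\le C|y|^{\kappa-2}p_x(y)$. Hence $|P_x(y)|\le C\omega(\rho)^4s^{\kappa-1}$. On the other hand, $|\Delta w|(B_{s/2})\le Crs^{d-2+\kappa}$ by \eqref{e:cacc} and \eqref{e:w}. Thus \eqref{e:dyadic} is bounded by $Crs\,\omega(\rho)^4$. We sum over $s=2^{-j}\rho$, and we use that $|J_s(P_x,w)|\le Crs\to0$ as $s\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
We check the hypotheses of Whitney's theorem in four steps.

\emph{Step 1. Variation of the slope.} Let $x,x'\in K$ and $r\le\rho\le R/2$. Let $a'\in L$ and $\zeta:=\xi_x(a')$. Since $\de_\zeta p_x=0$, \eqref{e:slope} gives $n\cdot\zeta=s_x\cdot a'$. Using \eqref{e:slope} at $x'$ and then \eqref{e:lip}, we find
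$$(s_x-s_{x'})\cdot a'=\big(P_{x'},\de_\zeta(p_{x'}-p_x)\big)=(P_x^\zeta,p_{x'}-p_x)+O(r^2|a'|).$$
By \eqref{e:c3} and \eqref{e:v},
\begin{equation}\label{e:s1}
\big|(s_x-s_{x'})\cdot a'-J_\rho(P_x^\zeta,v)\big|\le C|a'|\big(r\omega(\rho)^2+r^2/\rho\big).
\end{equation}
By \eqref{e:rate} we have $\|\de_\xi u^x\|_{\kappa,\rho}\le C|\xi|/\rho$ for every $\xi\in\Pi$. So, by \eqref{e:secant}, replacing $v$ with $\de_{\xi_x(\pi h)}u^x$ costs at most $Cr^2/\rho$ in this norm. From \eqref{e:s1} and \eqref{e:v} we conclude that
\begin{equation}\label{e:s2}
|s_{x'}-s_x-A_x^\rho\pi h|\le C\big(r\omega(\rho)^2+r^2/\rho\big)\qquad\text{and}\qquad\|\de_{\xi_x(\pi h)}u^x\|_{\kappa,\rho}\le Cr.
\end{equation}

\emph{Step 2. The trapezoid rule.} We claim that
\begin{equation}\label{e:trap}
\big|n\cdot h-\tfrac12(s_x+s_{x'})\cdot\pi h\big|\le Cr^2\omega(r).
\end{equation}
Let $\rho:=r/\omega(r)$. For $r_0$ small we have $2r\le\rho\le\min\{\sqrt r,R/2\}$, and so $\omega(\rho)\le C\omega(r)$. Consider the smooth function $f(\tau):=P_x(\de)(u*\varphi_\rho)(x+\tau h)$ on $[0,1]$. It satisfies
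\begin{align*}
f(1)-f(0)&=J_\rho(P_x,w)=O\big(r\rho\,\omega(r)^4\big),\\
f'(0)&=J_\rho(P_x,v)=n\cdot h-s_x\cdot\pi h+O\big(r\rho\,\omega(r)^2\big),\\
f''(0)&=J_\rho(P_x^h,v)=(s_x-s_{x'})\cdot\pi h+O\big(r^2\omega(r)^2+r^3/\rho\big),\\
|f'''|&\le Cr^2\rho^{-1}\|v\|_{\kappa,\rho}\le Cr^3/\rho.
\end{align*}
The first line is \eqref{e:c4}. The second follows from \eqref{e:c1}, \eqref{e:slope} and \eqref{e:v}. The third follows from \eqref{e:secant}, \eqref{e:v} and \eqref{e:s1} with $a'=\pi h$. In the fourth we let all derivatives but one $\de_h$ fall on $\varphi_\rho$. All the errors are $O(r^2\omega(r))$, so Taylor's formula gives \eqref{e:trap}.

\emph{Step 3. Construction of the curvature.} As $\rho\to0$, the operator $A_x^\rho$ may diverge in those directions of $L$ which are not approached by other points of $K$. We therefore freeze it in these directions.

Let $\rho_0\le R/2$ be small, $\rho_{i+1}:=\rho_i^2$ and $\omega_i:=\omega(\rho_i)=2^{-\eps i}\omega_0$. We omit the dependence on $x$, and we write $A_i:=A_x^{\rho_i}$ and $\nu_i(a):=\|\de_{\xi_x(a)}u^x\|_{\kappa,\rho_i}$. Each $\nu_i$ is a Hilbertian seminorm on $L$. By \eqref{e:three} and \eqref{e:c2},
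\begin{equation}\label{e:nu}
\nu_i(a)\le C|a|+C\rho_i^c\nu_{i+1}(a),\qquad|(A_{i+1}-A_i)a|\le C\omega_i^2\big(|a|+\nu_{i+1}(a)\big),
\end{equation}
with $C$ independent of $\rho_0$. Let $T_i\ge0$ be the symmetric operator such that $|T_ia|=\rho_{i+1}^c\nu_{i+2}(a)$, and let $Q_i:=T_i^2(I+T_i^2)^{-1}$. Diagonalizing $T_i$, we see that
\begin{equation}\label{e:Q}
|Q_ia|+|T_iQ_ia|\le2|T_ia|,\qquad|(I-Q_i)a|+|T_i(I-Q_i)a|\le2|a|.
\end{equation}
We define symmetric operators $\tilde A_i$ recursively by
$$\tilde A_0:=A_0,\qquad Y_i:=\tilde A_i-A_{i+1},\qquad\tilde A_{i+1}:=A_{i+1}+Q_iY_iQ_i.$$
We claim that, if $\rho_0$ is small enough, then for all $i$
\begin{equation}\label{e:ind}
|(\tilde A_i-A_i)a|\le\omega_i^2\nu_{i+1}(a)\qquad\text{and}\qquad|\tilde A_{i+1}-\tilde A_i|\le C\omega_i^2.
\end{equation}
The first inequality is trivial for $i=0$. If it holds for some $i$, then \eqref{e:nu} gives
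$$|Y_ia|\le C\omega_i^2\big(|a|+\nu_{i+1}(a)\big)\le C\omega_i^2\big(|a|+|T_ia|\big).$$
By \eqref{e:Q} and the smallness of $\rho_0$,
$$|Q_iY_iQ_ia|\le C\omega_i^2\rho_{i+1}^c\nu_{i+2}(a)\le\omega_{i+1}^2\nu_{i+2}(a).$$
This is the first inequality for $i+1$. By \eqref{e:Q} we also have $|Y_i(I-Q_i)|\le C\omega_i^2$, and the same bound holds for the transpose $(I-Q_i)Y_i$. Since
$$\tilde A_i-\tilde A_{i+1}=Y_i(I-Q_i)+(I-Q_i)Y_iQ_i,$$
the second inequality follows.

We now fix $\rho_0$. By \eqref{e:ind}, $\tilde A_i$ converges to a symmetric operator $A_x$, bounded uniformly in $x$, and
\begin{equation}\label{e:limit}
|A_x-\tilde A_i|\le C\omega_i^2.
\end{equation}

We also need a rough bound on the dependence on $x$. The functions $u$, $\xi_x$ and $P_x$ are Lipschitz. Hence $A_{i+1}$ and $T_i^2$ are bounded and Lipschitz in $x$, with constants at most a fixed power of $1/\rho_i$. By the resolvent identity, the same holds for $Q_i$. As $|Q_i|\le1$, the recursion gives
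$$\mathrm{Lip}(\tilde A_{i+1})\le\mathrm{Lip}(\tilde A_i)+2\,\mathrm{Lip}(A_{i+1})+2\sup_K|Y_i|\,\mathrm{Lip}(Q_i).$$
So there is $\beta\ge1$ such that $\mathrm{Lip}(\tilde A_i)\le C\rho_i^{-\beta}$ for all $i$.

\emph{Step 4. Conclusion.} We assume $2r_0\le\rho_0^{2\beta}$. Given distinct $x,x'\in K$, let $i$ be the largest index such that $\rho_i^{2\beta}\ge r$. Then $\omega_i\le C\omega(r)$ and $\rho_{i+1}\ge r$. By \eqref{e:limit},
$$|A_{x'}-A_x|\le C\omega_i^2+C\rho_i^{-\beta}r\le C\omega(r).$$
By \eqref{e:s2} we have $\nu_{i+1}(\pi h)\le Cr$. So \eqref{e:ind} and \eqref{e:limit} give $|(A_x-A_i)\pi h|\le Cr\omega_i^2$. Using \eqref{e:s2} with $\rho=\rho_i$, and then \eqref{e:trap}, we obtain
$$|s_{x'}-s_x-A_x\pi h|\le Cr\omega(r),\qquad\big|n\cdot h-s_x\cdot\pi h-\tfrac12A_x\pi h\cdot\pi h\big|\le Cr^2\omega(r).$$
Recall that $r\le2|\pi h|$ and that $\omega$ is concave near zero. By Whitney's theorem, there is $g\in C^{2,\omega}(L)$ with
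$$g(\pi x)=n\cdot x,\qquad\nabla g(\pi x)=s_x,\qquad D^2g(\pi x)=A_x\qquad\text{for all }x\in K.$$
Letting $n$ run over an orthonormal basis of $L^\perp$ concludes the proof.\qed

\section{Smoothness of the nondegenerate strata: Proof of Theorem \ref{t:smooth}}\label{s:smooth}

We follow the scheme of \cite{FS,FZ}, which combines polynomial approximations of increasing order with a dimension reduction. Here the approximations can be chosen to be exact solutions, and Corollary \ref{c:three} takes the place of the frequency formulas.

The set $\NN:=\NN^\kappa_k$ is relatively open in $\SS^\kappa_k$, and so it is locally compact. We let $\GG$ be the set of $x\in\NN$ for which there are radii $r_i\to0$ and a set $S\subset L_x\setminus\{0\}$ such that:
\begin{itemize}
\item every $e\in S$ is the limit of a sequence $(x_i-x)/r_i$ with $x_i\in\SS^\kappa$;
\item no nonzero homogeneous polynomial on $L_x$ vanishes on $S$.
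\end{itemize}

\subsection{Polynomial solutions}
Fix a point of $\GG$, translate it to the origin, and write $p:=p_0$ and $L:=L_0$. We use coordinates $(a,z)\in L\times L^\perp=\Pi$. Every polynomial on $\Pi$ has a unique even harmonic extension to $\R^d$. The extension commutes with translations of $\Pi$ and preserves the degree of each homogeneous component.

We call \emph{model} the extension $P$ of a polynomial of the form
$$\sum_{|\beta|=\kappa}f_\beta(a,z)\,\big(z-g(a)\big)^\beta,$$
where $f_\beta$ and $g:L\to L^\perp$ are polynomials, $g(0)=0$, and $\sum f_\beta(0)z^\beta>0$ for $z\ne0$. We say that the model is \emph{tangent} if $Dg(0)=0$ and $\sum f_\beta(0)z^\beta=p(z)$. Since $0\in\NN$, the polynomial $p$ is a tangent model.

A model is harmonic, and it is nonnegative on $\Pi$ near the origin, so it is a solution there. Hence $u-P\in\CC(R)$ for small $R$, and $u-P$ is harmonic outside $\Lambda(u)$. By Lemma \ref{l:cone}, Corollary \ref{c:three} applies to $u-P$ with any degree $\ell$, in a ball whose radius depends on $\ell$. The same holds for small translations of $P$ along $\Pi$, and in balls centered at nearby points of $\SS^\kappa$.

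For $\ell\ge\kappa$, let $\TT_\ell$ be the space of the even polynomials $q\in\PP_\ell$ whose trace on $\Pi$ has the form
$$-\gamma(a)\cdot\nabla p(z)+\sum_{|\beta|=\kappa}\tilde f_\beta(a,z)z^\beta,$$
where $\gamma:L\to L^\perp$ and $\tilde f_\beta$ are homogeneous polynomials of degrees $\ell-\kappa+1$ and $\ell-\kappa$. We choose $\gamma$ and $\tilde f_\beta$ to depend linearly on $q$. Given a tangent model $P$, we denote by $P[q]$ the polynomial obtained by replacing $g$ and $f_\beta$ with $g+\gamma$ and $f_\beta+\tilde f_\beta$.

If $\ell>\kappa$, then $P[q]$ is a tangent model and $P[q]=P+q+O(|y|^{\ell+1})$. For every $\ell\ge\kappa$ and all small $\vartheta>0$, the polynomial $P[\vartheta q]$ is a model, it is a solution in a ball independent of $\vartheta$, and
\begin{equation}\label{e:model}
P[\vartheta q]=P+\vartheta q+O\big(\vartheta^2|y|^\ell+\vartheta|y|^{\ell+1}\big).
\end{equation}

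\begin{lemma}\label{l:blow}
Let $P$ be a tangent model, let $r_i$ be as in the definition of $\GG$, and let $M_i>0$. If $(u-P)(r_i\,\cdot)/M_i$ converges in $L^2_{loc}(\R^d)$ to some $q\in\PP_\ell$, with $\ell\ge\kappa$, then $q\in\TT_\ell$.
\end{lemma}

\begin{proof}
Let $e\in S$, and let $x_i=(a_i,z_i)\in\SS^\kappa$ be such that $x_i/r_i\to e$. Then $\tau_i:=z_i-g(a_i)=o(r_i)$. Both $u$ and $P(\cdot-\tau_i)$ vanish to order $\kappa$ at $x_i$. By \eqref{e:contr}, the function $w_i:=u-P(\cdot-\tau_i)$ satisfies
\begin{equation}\label{e:wi}
\|w_i(x_i+\cdot)\|_{\kappa,\rho}\le C\|w_i(x_i+\cdot)\|_{\kappa,r_i}\qquad\text{for }\rho\le r_i.
\end{equation}
On every ball of radius comparable to $r_i$ centered at the origin, we have
$$w_i=u-P+\tau_i\cdot\nabla p+o(|\tau_i|r_i^{\kappa-1}).$$
Hence a subsequence of $w_i(r_i\,\cdot)/(M_i+|\tau_i|r_i^{\kappa-1})$ converges to $\lambda q+\tau\cdot\nabla p$, where $\lambda\ge0$, $\tau\in L^\perp$ and $\lambda+|\tau|=1$. By \eqref{e:wi}, this polynomial vanishes to order $\kappa$ at $e$. If $\tau\ne0$, then $\tau\cdot\nabla p$ is a nonzero polynomial of degree $\kappa-1$. Therefore $\lambda>0$.

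Write the trace of $q$ as $\sum_jq_j(a,z)$, where $q_j$ is $j$-homogeneous in $z$ and $(\ell-j)$-homogeneous in $a$. We have shown that
$$q_j(e,\cdot)=0\quad\text{for }j\le\kappa-2,\qquad q_{\kappa-1}(e,\cdot)\in\{\tau\cdot\nabla p:\ \tau\in L^\perp\}.$$
These conditions express the vanishing at $e$ of finitely many homogeneous polynomials on $L$. They hold for all $e\in S$, hence for all $e\in L$. This means that $q\in\TT_\ell$.
\end{proof}

\begin{prop}[Expansions of every order]\label{p:exp}
Let $K\subset\NN$ be compact and $\ell\ge\kappa$. There is $C_\ell$ such that, for every $x\in\GG\cap K$, there is a tangent model $P$ at $x$ with
$$|u^x(y)-P(y)|\le C_\ell|y|^\ell\qquad\text{for }|y|\le1/C_\ell.$$
The degrees and the coefficients of its defining polynomials $f_\beta$, $g$ are bounded by $C_\ell$.
\end{prop}

\begin{proof}
For $\ell=\kappa$ we take $P=p_x$. We assume the claim for some $\ell$ and prove it for $\ell+1$, translating $x$ to the origin.

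We begin with an observation. Suppose that multiples of $(u-P)(r_i\,\cdot)$ are bounded in $L^2_{loc}(\R^d)$. By \eqref{e:cacc}, a subsequence converges in $L^2_{loc}$ to a locally bounded function. By \eqref{e:rate}, the sets $\Lambda(u)/r_i$ accumulate only on $\{p=0\}\cap\Pi=L$, so the limit is harmonic outside $L$. Since $L$ has codimension at least two in $\R^d$, the limit is harmonic in $\R^d$.

\emph{Step 1. There is a tangent model $P'$, with uniform bounds, such that $\|u-P'\|_{\ell,\rho}\to0$ as $\rho\to0$.} If $\ell=\kappa$, we take $P'=p$. If $\ell>\kappa$, a subsequence of $r_i^{-\ell}(u-P)(r_i\,\cdot)$ converges to a harmonic function $q$ with $|q|\le C_\ell|y|^\ell$. Thus $q\in\PP_\ell$, and $q\in\TT_\ell$ by Lemma \ref{l:blow}. The model $P':=P[q]$ satisfies $u-P'=O(|y|^\ell)$, and $\|u-P'\|_{\ell,r_i}\to0$ along the subsequence. The claim follows from \eqref{e:contr} applied in $B_{r_i}$.

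\emph{Step 2. For $w:=u-P'$, the norm $\|w\|_{\ell+1,\rho}$ stays bounded as $\rho\to0$.} Suppose not. Then \eqref{e:three}, with degree $\ell+1$, implies that $\|w\|_{\ell+1,\sigma}\to\infty$ as $\sigma\to0$. Let
$$\vartheta_i:=\|w\|_{\ell,r_i}\to0\qquad\text{and}\qquad\tilde w_i:=\frac{w(r_i\,\cdot)}{\vartheta_ir_i^\ell}.$$
Then $\|\tilde w_i\|_{L^2(B_1)}=1$. By \eqref{e:three} with degree $\ell+1$ and \eqref{e:contr} with degree $\ell$,
$$\|\tilde w_i\|_{\ell+1,s}\le o(1)+Cs^{-c}\quad\text{for }s\ge1,\qquad\|\tilde w_i\|_{\ell,s}\le C\quad\text{for }s\le1.$$
So a subsequence converges to a harmonic polynomial $q$ of degree at most $\ell$ which vanishes to order $\ell$ at the origin, and $\|q\|_{L^2(B_1)}=1$. By Lemma \ref{l:blow}, $q\in\TT_\ell$.

Let $w_i':=u-P'[\vartheta_iq]$. Then $w_i'=O(|y|^\ell)$, and by \eqref{e:model} and Step 1 we have
$$\|w_i'\|_{\ell,r_i}=o(\vartheta_i),\qquad\liminf_{\rho\to0}\|w_i'\|_{\ell,\rho}\ge\vartheta_i-C\vartheta_i^2.$$
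For large $i$ this contradicts \eqref{e:contr}.

\emph{Step 3. Uniformity.} By Step 2 and \eqref{e:contr}, we have $\|w\|_{\ell+1,\rho}\le C\|w\|_{\ell+1,R}$ for $\rho\le R$. The radius $R$ has to be such that $P'$ is a solution in $B_R$ and Lemma \ref{l:cone} applies with $\delta_{\ell+1}$. By the compactness of $K$ and the bounds on $P'$, it can be chosen independently of $x$. The pointwise bound follows from \eqref{e:cacc}.
\end{proof}

\subsection{Proof of Theorem \ref{t:smooth}}
Let $x_0\in\GG$ and let $K$ be a compact neighborhood of $x_0$ in $\NN$. By Proposition \ref{p:exp}, at every $x\in\GG\cap K$ the function $u$ has a Taylor expansion of every order. Its truncations $T_{x,\ell}$ satisfy $|u-T_{x,\ell}|\le C|\cdot-x|^{\ell+1}$ near $x$, uniformly in $x$. Hence $|T_{x,\ell}-T_{x',\ell}|\le Cr^{\ell+1}$ in $B_r(x')$, where $r=|x-x'|$. By the equivalence of norms on polynomials of degree at most $\ell$, the hypotheses of Whitney's theorem hold for every $\ell$.

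We thus obtain $F\in C^\infty(\R^d)$ such that $F(x+y)=p_x(y)+O(|y|^{\kappa+1})$ for all $x\in\GG\cap K$. Let $n_j$ be a basis of the orthogonal complement of $L_{x_0}$ in $\Pi$. The functions $(\de_{n_j}p_{x_0})(\de)F$ vanish on $\GG\cap K$. As in Step 3 of Section \ref{s:lip}, their differentials along $\Pi$ are independent at $x_0$. This proves (i).

We turn to (ii). By Theorem \ref{t:lip}, every limit of a sequence $(x_i-x)/r_i$, with $x_i\in\SS^\kappa$ and $r_i\to0$, belongs to $L_x$. If $k=1$, it follows that $\NN\setminus\GG$ consists of isolated points of $\SS^\kappa$, and so it is countable.

In general, suppose that $\HH^s(\NN\setminus\GG)>0$ for some $s>k-1$. By the density theorem for $\HH^s_\infty$ \cite[\S3]{Si}, there are $x\in\NN\setminus\GG$, $c>0$ and $r_i\to0$ such that $\HH^s_\infty(\NN\cap B_{r_i}(x))\ge cr_i^s$. Along a subsequence, the closures of the sets $(\NN\cap B_{r_i}(x)-x)/r_i$ converge in the Hausdorff distance to a compact set $S\subset L_x$ with $\HH^s_\infty(S)\ge c$. The zero set of a nonzero polynomial on $L_x$ has dimension at most $k-1$, so it cannot contain $S\setminus\{0\}$. Hence $x\in\GG$, a contradiction.

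Finally, if $d=3$, then $\SS^\kappa_0$ is discrete and $\SS^\kappa_1=\NN^\kappa_1$. The last claim of the theorem follows from (i) and (ii).\qed

\section{The classical obstacle problem: Proof of Theorem \ref{t:classical}}\label{s:classical}

We repeat Sections \ref{s:prelim}--\ref{s:main} with $\kappa=2$, with $\Sigma$ in place of $\SS^\kappa$, and with $\R^d$ in place of $\Pi$. The coincidence set is now $\{u=0\}$, and all translations and rotations are allowed. The equation entered those sections only through the following facts.

\begin{itemize}
\item \emph{Theorem \ref{t:known}.} The solution is locally $C^{1,1}$ and the set $\Sigma$ is relatively closed. The blow-up $p_x$ is a nonnegative quadratic form with $\Delta p_x=1$, and it depends continuously on $x$ \cite{Ca}. By \cite{CSV18}, the estimate \eqref{e:known} holds locally uniformly on $\Sigma$, with a different dimensional exponent, which we call $8\eps$.

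\item \emph{Lemma \ref{l:class}(i).} On $\{u_1>u_2\}$ we have $\Delta(u_1-u_2)=1-\chi_{\{u_2>0\}}\ge0$, and $u_1-u_2$ is harmonic outside the two coincidence sets. The function $Xu_1$ is continuous, is harmonic in $\{u_1>0\}$, and vanishes elsewhere. Moreover, $p_x$ is a solution.

\item \emph{Lemma \ref{l:cone}.} For $x_0\in\Sigma_k$, the set $Z=\{p_{x_0}=0\}\cap\de B_1$ is empty or is a sphere of dimension $k-1\le d-3$. So it has zero capacity.

\item \emph{Harmonicity.} In \eqref{e:rate2} and in Lemma \ref{l:four} we need $\de_\xi p_x$ and $Xp_x$ to be harmonic, but not $p_x$ itself. This holds because $\Delta p_x$ is constant.
\end{itemize}

With these replacements, the proofs of Theorems \ref{t:lip} and \ref{t:main} apply without change.\qed

\end{document}
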